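# Star-shaped domains far from all toric domains, and universality of Banach–Mazur geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $2n\ge4$ there are smooth star-shaped domains at arbitrarily large symplectic Banach–Mazur distance from all star-shaped toric domains. In dimensions six and higher, toric domains approximate our examples no better than a round ball does, up to an additive constant. We also prove that the space of star-shaped domains contains an isometric copy of $\ell^\infty$, and that its smooth part contains every separable metric space quasi-isometrically. The main tool is a new rigidity theorem for Hamiltonian images of product tori, valid in all dimensions.

## 1. Introduction

Most of what is known about symplectic embeddings concerns toric domains. It is therefore natural to ask how well toric domains represent general ones. For convex domains, John's theorem provides a toric model, an ellipsoid, up to a bounded factor. An analogous theorem for star-shaped domains would reduce all their embedding problems to toric ones, up to a constant.

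We show that there is no such theorem in any dimension $2n\ge4$. We also show that the metric space which records these embedding problems is universal. Both results develop the Banach–Mazur theorems of Hind and Zhang [HZ].

### 1.1. Notation and shape invariants

Throughout, $n\ge2$ and $\mu\colon\mathbb C^n\to\mathbb R^n_{\ge0}$ is the moment map $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$. Its values are denoted by $u$. We write $B(a)=\{\pi|z|^2<a\}$, $Z(a)=\{\pi|z_1|^2<a\}$ and $\lambda X=\{\sqrt\lambda\,z\mid z\in X\}$.

Let $\mathcal S$ be the set of bounded open subsets of $\mathbb C^n$ that are star-shaped about the origin. Let $\mathcal T\subset\mathcal S$ consist of all toric ones, $\mu^{-1}(\Omega)$, with no convexity or monotonicity condition on $\Omega$. A domain is *smooth* if its radial function is smooth. The coarse Banach–Mazur pseudometric of Ostrover and Polterovich is
$$d_{\rm BM}(X,Y)=\inf\{\log\lambda\mid X\hookrightarrow\lambda Y,\ Y\hookrightarrow\lambda X\},$$
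where the arrows are independent symplectic embeddings. A domain with continuous radial function can be smoothed by an arbitrarily small change in $d_{\rm BM}$. The smoothing can preserve torus symmetry and inclusions with round balls.

For $0<r\le s$, put $L(r,s)=\mu^{-1}(r,s,\dots,s)$. For $m\in\mathbb Z^n$, put $|m|=m_1+\dots+m_n$, a signed sum. The classes on $L(r,s)$ of Maslov index $2|m|$ have the areas
$$|m|\,r+(s-r)\mathbb Z. \tag{1.1}$$
The *Hamiltonian shape* $\operatorname{Sh}_H(X)$ is the set of $(r,s)$ such that $X$ contains a Hamiltonian image of $L(r,s)$. It descends from the invariant of Sikorav and Eliashberg [Si, El]. On each compact subset, a symplectic embedding of a star-shaped domain agrees with a compactly supported Hamiltonian diffeomorphism [EH]. Hence $\operatorname{Sh}_H$ is monotone under embeddings within $\mathcal S$.

### 1.2. Rigidity of product tori

The intersection theorems of Hind–Kerman [HK] and Hind–Zhang [HZ] force a torus in a four-dimensional cylinder to meet specified toric fibers. Their proofs use four-dimensional foliations by holomorphic curves. Our first result constrains the fibers met by a torus in any dimension.

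Fix $(r,s)$ and $\rho>0$. Call a compact set $A\subset\mathbb R^n$ *non-resonant* if, for some $m\in\mathbb Z^n$, the set $\langle m,A\rangle$ lies in a closed interval of length at most $\rho$ that is disjoint from (1.1).

**Theorem A.** *Let $s\ge(n+1)r$ and $0<6n\rho<r$. Let $L$ be a Hamiltonian image of $L(r,s)$.*

*(i) The set $\mu(L)\cap[\rho,\infty)^n$ is not a finite disjoint union of non-resonant sets.*

*(ii) Suppose that $\mu(L)\cap\{u_1\ge\rho\}$ is the disjoint union of compact sets $A_0,\dots,A_N$, with $A_1,\dots,A_N$ non-resonant. Then $A_0$ contains a point with $u_1\ge r$.*

The vector $m$ may differ from piece to piece, and the constant does not depend on the number of pieces. Both features are needed below. Theorem A does not recover the sharp thresholds of [HK, HZ], but it applies to domains with arbitrarily many branches.

### 1.3. Distance from toric domains

Dardennes–Gutt–Ramos–Zhang [DGRZ] found toric domains arbitrarily far from the convex ones. In the other direction, [HZ, Theorem F] gives a convex domain at distance at least $0.041$ from the convex and concave toric domains. That paper also observes that the example of Haim-Kislev–Ostrover [HKO] is at positive distance from the monotone toric domains. Barcodes impose restrictions on toric domains [BG], but they are not stable under $d_{\rm BM}$; see [Us].

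**Theorem B.** *For every sufficiently large $\Lambda$ there is a smooth $X\in\mathcal S$ with $B(1)\subset X\subset B(\Lambda)$ and*
$$d_{\rm BM}(X,\mathcal T)\ \ge\ \begin{cases}\frac1{100}\log\Lambda,& n=2,\\[2pt] \frac12\log\Lambda-\frac12\log(4n),& n\ge3.\end{cases}$$

Any such $X$ is within $\frac12\log\Lambda$ of $B(\sqrt\Lambda)$. So the order of growth is optimal, and for $n\ge3$ the leading coefficient is optimal too. By John's theorem, examples with this growth cannot be convex.

In dimension four the proof is of Kakeya type. A toric domain satisfying two mild conditions needs a definite volume to contain an interval of product tori. A non-toric domain can overlap the same tori in arbitrarily small volume. In higher dimensions we use a separate argument, and the example is the part of a ball on which the angular momentum is small.

### 1.4. Universality

Cristofaro-Gardiner–Hind [CGH1] found quasi-flats of every finite rank in $(\mathcal S,d_{\rm BM})$ for $n=2$. Usher [Us] had done so in all dimensions for the larger, fine distance. For $n=2$, [HZ, Theorem G] shows that $\mathcal S$ is not locally compact, using domains at mutual distance less than $\log\frac53$.

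**Theorem C.** *(i) There are domains $X_t\in\mathcal T$, indexed by $t\in\ell^\infty$, such that for all $\lambda>0$*
$$X_t\hookrightarrow\lambda X_{t'}\iff \sup_j\,(t_j-t'_j)\le\log\lambda .$$
*Thus $d_{\rm BM}(X_t,X_{t'})=\|t-t'\|_\infty$, and every separable metric space embeds isometrically in $(\mathcal S,d_{\rm BM})$.*

*(ii) Every separable metric space embeds quasi-isometrically in the subspace of smooth domains.*

**Remark 1.1.** Part (i) cannot hold with smooth domains. By Arzelà–Ascoli, they form a countable union of totally bounded sets. By Baire's theorem, they contain no bi-Lipschitz copy of an infinite-dimensional Banach space.

**Corollary 1.2.** *There is a constant $C_n$ with the following property. For each large $\Lambda$ there are infinitely many smooth domains between $B(1)$ and $B(\Lambda)$, none of which embeds in $\Lambda/C_n$ times another.*

## 2. Proof of Theorem A

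The function $\langle m,\mu\rangle$ generates a Hamiltonian loop of Maslov index $2|m|$. As in Seidel's construction [Se], such a loop relates a shift in degree to a shift in action. We apply this relation separately over each piece of $\mu(L)$.

To separate the pieces we use sheaves. Taking the Fourier transform of a quantized rotation is an idea of Tamarkin and Chiu [Ta, Chi], applied to toric domains by B. Zhang [Zh]. The persistence viewpoint follows Asano–Ike [AI].

### 2.1. Background

Let $\mathbf k=\mathbb F_2$, and let $E$ be an open subset of a Euclidean space. We use unbounded derived categories of sheaves of $\mathbf k$-vector spaces on $E\times\mathbb R_t$. Convolution in $t$ is denoted by $*$, and $R\pi_{y!}$ is compactly supported pushforward along a variable $y$.

The Tamarkin category $\mathcal D(E)$ is the full subcategory of objects $G$ for which $G*\mathbf k_{\{t\ge0\}}\to G$ is an isomorphism. Such objects satisfy $R\pi_{t!}G=0$. For continuous $g\colon E\to\mathbb R$, the object $T_gG=G*\mathbf k_{\{t\ge g\}}$ is the translate of $G$ by $g$. If $g\le g'$, there is a natural morphism $T_gG\to T_{g'}G$. In particular we have $\tau_c\colon G\to T_cG$ for $c\ge0$.

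We call $G$ *$c$-torsion* if $\tau_c=0$. If two terms of a distinguished triangle are $c$-torsion and $c'$-torsion, the third is $(c+c')$-torsion.

Kernels are composed by $K\circ G=R\pi_{y!}(K*G)$, where $y$ is the common variable. The unit is $\mathbf 1=\mathbf k_{\{x=y,\,t\ge0\}}$, and the trace is $\operatorname{Tr}G=R\pi_{x!}(G|_{x=y})$. The reduced microsupport $\operatorname{ss}(G)\subset T^*E$ is the closure of the set of $(x,\xi/\tau)$ with $(x,t;\xi,\tau)\in SS(G)$ and $\tau>0$. We identify $T^*\mathbb R^n$ with $\mathbb C^n$.

We use the following standard facts [KS, Ta, GS, GKS]; see [Zh] for the unbounded setting.

**(S1)** If $\operatorname{ss}(G)$ has no point over an open set $U\subset E$, then $G$ vanishes over $U$.

**(S2)** We have $SS(G\boxtimes G')\subset SS(G)\times SS(G')$. Let $H$ be a sheaf on $E\times\mathbb R^d_w$. Every point of $SS(R\pi_{w!}H)$ is a limit of $T^*E$-components of points of $SS(H)$ whose $dw$-components tend to zero. The same holds for $SS(H|_{w=0})$, with the condition $w\to0$ instead. Consequently, if $\operatorname{ss}(G)$ is compact, then
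$$\operatorname{ss}(K\circ G)\subset\{(a,b)\mid (a,(y,-\eta))\in\operatorname{ss}(K),\ ((y,\eta),b)\in\operatorname{ss}(G)\text{ for some }(y,\eta)\}.$$

**(S3)** Each compactly supported Hamiltonian diffeomorphism $\Phi$ has a kernel $K_\Phi\in\mathcal D(\mathbb R^n\times\mathbb R^n)$ that is invertible under composition and satisfies $\operatorname{ss}(K_\Phi)\subset\{(\Phi(y,\eta),(y,-\eta))\}$.

### 2.2. The torus action

**Lemma 2.1.** *There is $K\in\mathcal D(\mathbb R^n_\theta\times\mathbb R^n_x\times\mathbb R^n_y)$ with the following properties.*

*(a) $K|_{\theta=0}\cong\mathbf 1$, and $K(\theta+m)\cong K[2|m|]$ for $m\in\mathbb Z^n$.*

*(b) On $\operatorname{ss}(K)$ we have $-\sigma=\mu(x,\xi)=\mu(y,\eta)$, where $\sigma$ is dual to $\theta$.*

*(c) $K$ is the external convolution of $n$ copies of the kernel for $n=1$. For $n=1$, the nonzero cohomology sheaves of $\operatorname{Tr}K$ are $\mathbf k_{(i-1,i]\times[0,\infty)}$ in degree $1-2i$, for $i\in\mathbb Z$.*

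*Proof.* Let $n=1$. For $j\in\mathbb Z$ and $\theta\in I_j=(\frac{j-1}2,\frac{j+1}2)$, put
$$a=\tan\pi(\theta-\tfrac j2),\qquad y_j=(-1)^jy,\qquad v=\tfrac12(x+y_j),$$
$$S_j=\zeta(x-y_j)+a(\zeta^2+v^2),\qquad K_j=R\pi_{\zeta!}\mathbf k_{\{t\ge S_j\}}[j+1].$$
For $a\ne0$, the critical value of $S_j$ in $\zeta$ is
$$S=\tfrac14\big(a(x+y_j)^2-a^{-1}(x-y_j)^2\big).$$
Hence $K_j=\mathbf k_{\{t\ge S\}}[j+1]$ where $a>0$, and $K_j=\mathbf k_{\{t\ge S\}}[j]$ where $a<0$.

Passing from $j$ to $j+1$ replaces $(a,y_j)$ by $(-1/a,-y_j)$, which preserves $S$. So $K_j$ and $K_{j+1}$ agree on their overlap. There are no triple overlaps, and the $K_j$ glue to an object $K$. Translation by $1$ carries the gluing data to its shift by $[2]$. At $\theta=0$, integration in $\zeta$ gives $\mathbf 1$. This proves (a).

For (b), apply (S2). Since $\partial_xS_j=\zeta+av$, the variable $\zeta$ converges along the sequences occurring there. Thus $(\sigma,\xi,\eta)=-(\partial_\theta S_j,\partial_xS_j,\partial_yS_j)$ at a point where $\partial_\zeta S_j=0$. At such a point $x=v-a\zeta$ and $y_j=v+a\zeta$. All three quantities in (b) then equal $\pi(1+a^2)(\zeta^2+v^2)$.

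For (c), set $x=y$. If $j=2i-1$, then $S_j=2x\zeta+a\zeta^2$ has signature $(1,1)$. So $\operatorname{Tr}K=\mathbf k_{\{t\ge0\}}[2i-1]$ over $(i-1,i)$. If $j=2i$ and $\theta\in(i-\frac12,i]$, then $S_j=a(\zeta^2+x^2)$ with $a\le0$. The set $\{S_j\le t\}$ is the whole plane for $t\ge0$, and has no compactly supported cohomology for $t<0$. So the same formula holds over $(i-\frac12,i]$.

For general $n$, take the external convolution. It is locally defined by a sum of the functions $S_j$, and the same computation proves (a) and (b). ∎

Define
$$\widehat K=R\pi_{\theta!}\,T_{-\langle\theta,u\rangle}K\in\mathcal D(\mathbb R^n_u\times\mathbb R^n_x\times\mathbb R^n_y).$$
The translation changes $\sigma$ to $\sigma+u$. Therefore (S2) gives
$$\mu(x,\xi)=\mu(y,\eta)=u\quad\text{on }\operatorname{ss}(\widehat K).\tag{2.1}$$
For locally closed $W\subset\mathbb R^n_u\times\mathbb R_t$ and $A\subset\mathbb R^n$, put
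$$\Psi(W)=R\pi_{u!}(\widehat K*\mathbf k_W)[n],\qquad \Psi(A,g)=\Psi(\{u\in A,\ t\ge g(u)\}).$$
This is an exact functor of the sheaf $\mathbf k_W$.

**Lemma 2.2.** *(a) $\Psi(\mathbb R^n,0)\cong\mathbf 1$, and $\Psi(A,g+\langle m,\cdot\rangle)\cong\Psi(A,g)[2|m|]$.*

*(b) $\operatorname{ss}\Psi(A,0)\subset\mu^{-1}(\bar A)\times\mu^{-1}(\bar A)$.*

*(c) Let $Z\subset\mathbb R^n_{\ge0}$ be compact. Let $G$ be a kernel such that $\operatorname{ss}(G)$ is a compact subset of $\mu^{-1}(Z)\times\mathbb C^n$. Then $G\cong\Psi(Z,0)\circ G$. If $g\ge u_i$ on $Z$ for some $i$, the morphism $G\to\Psi(Z,g)\circ G$ is zero.*

*(d) If $A\subset\mathbb R^n_{\ge0}$ is bounded and $u_i\le\rho$ on $A$, then $\Psi(A,0)$ is $\rho$-torsion.*

*Proof.* (a) Integrate first in $u$. Over $\theta\neq0$ the result vanishes, since $R\pi_{t!}K=0$. Over $\theta=0$ it is $\mathbf 1[-n]$. For the second statement, the substitution $\theta\mapsto\theta+m$ gives $T_{\langle m,u\rangle}\widehat K\cong\widehat K[2|m|]$.

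(b) This follows from (2.1) and (S2).

(c) Let $O=\mathbb R^n_{\ge0}$. By (2.1) and (S1), $\widehat K$ vanishes off $O$. Hence $\Psi(O,0)\to\Psi(O,u_i)$ is a morphism $\mathbf 1\to\mathbf 1[2]$. It is zero because $H^2(\mathbb R^n\times[0,\infty))=0$. By (2.1), (S2) and (S1), $\widehat K\circ G$ vanishes off $Z$. So $O$ may be replaced by $Z$ after composing with $G$. Finally, the morphism in question factors through $\Psi(Z,u_i)\circ G$.

(d) By (b), we may apply (c) with $G=\Psi(A,0)$, $Z=\bar A$ and $g=\rho$. ∎

### 2.3. The persistence module of a torus

Let $L=\Phi(L(r,s))$, for the moment with any $s\ge r$. Put
$$p=(r,s,\dots,s),\qquad d=s-r,\qquad Z=\mu(L),\qquad F=K_\Phi\circ\Psi(\{p\},0).$$
Lemma 2.2(c) applies to $F$ and $Z$. By Lemma 2.2(a),
$$T_{\langle\beta,p\rangle}F\cong F[2|\beta|]\qquad(\beta\in\mathbb Z^n).\tag{2.2}$$

For a kernel $G$, let $V_c(G)$ be the stalk of $H^0\operatorname{Tr}(K_\Phi^{-1}\circ G)$ at $t=-c$. This is a cohomological functor with $V_c(T_aG)=V_{c+a}(G)$. The morphisms $\tau_a$ make $V(G)$ a persistence module.

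**Lemma 2.3.** *$V(F)$ is a direct sum of interval modules $(e-r,e]$. The endpoints $e$ that occur form the set*
$$\mathcal E=\{kd-ir\mid k,i\in\mathbb Z,\ 0\le 2i\le n-1\}.$$

*Proof.* Let $n=1$ and $a>0$. Integrating the constant sheaf on $\{i-1<\theta\le i,\ t\ge-a\theta\}$ in $\theta$ gives $\mathbf k_{[-ia,(1-i)a)}$. By Lemma 2.1(c),
$$\operatorname{Tr}\Psi(\{a\},0)\cong\bigoplus_{j\in\mathbb Z}\mathbf k_{[ja,(j+1)a)}[-2j].$$
The complex splits because $\operatorname{Ext}^{\ge2}$ vanishes between constructible sheaves on the line.

For general $n$, the trace is the convolution of these objects for $a=r,s,\dots,s$. As $\mathbf k_{[0,r)}$ is $s$-torsion, we have $\mathbf k_{[0,r)}*\mathbf k_{[0,s)}\cong\mathbf k_{[0,r)}\oplus\mathbf k_{[s,s+r)}[-1]$. After reindexing,
$$\operatorname{Tr}\Psi(\{p\},0)\cong\bigoplus_{\beta\in\mathbb Z^n}\ \bigoplus_{I\subset\{2,\dots,n\}}\mathbf k_{[\langle\beta,p\rangle,\langle\beta,p\rangle+r)}\big[\#I-2|\beta|\big].$$
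The summands in degree zero are those with $\#I=2|\beta|$. ∎

*Proof of Theorem A.* Since $d\ge nr$, distinct points of $\mathcal E\cup(-\mathcal E)$ are at least $r$ apart, and $\mathcal E\cap(-\mathcal E)=d\mathbb Z$. In particular, $V_c(F)\to V_{c'}(F)$ is an isomorphism of nonzero spaces for $-r<c\le c'\le0$. Put $\kappa=n\rho$, so that $r>6\kappa$ and $\rho\le\kappa/2$.

For an element $w$ at level $c$ of a persistence module, let $\delta(w)$ be its death time: the infimum of the levels $c'\ge c$ at which it maps to zero. Its *lifetime* is $\delta(w)-c$.

Suppose that we have a decomposition into non-resonant sets $A_1,\dots,A_N$ contradicting (i), or a decomposition $A_0,\dots,A_N$ as in (ii). Put $F_j=\Psi(A_j,0)\circ F$ and $A'=Z\setminus\bigcup A_j$. There is a distinguished triangle
$$\Psi(A',0)\circ F\to F\to\bigoplus_jF_j .$$
The set $A'$ is covered by the $n$ open sets $\{u_i<\rho\}$. Filtering it accordingly and using Lemma 2.2(d), we see that the first term is $\kappa$-torsion. Hence $\tau_\kappa$ kills the kernel and cokernel of
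$$\pi=(\pi_j)\colon V(F)\to\bigoplus_jV(F_j).$$

**Step 1.** *If $w\in V_c(F_j)$ has lifetime greater than $\kappa$, then $\operatorname{dist}(\delta(w),\mathcal E)\le\kappa$.*

Indeed, $\tau_\kappa w=\pi(v)$ for some nonzero $v$. Then $\delta(w)\le\delta(v)\le\delta(w)+\kappa$ and $\delta(v)\in\mathcal E$.

**Step 2.** *If $A_j$ is non-resonant and $v\in V_{-r/2}(F)$, then $\delta(\pi_jv)<-r/4$.*

Suppose not, and put $w=\pi_jv$. Since $\delta(w)\le0$, Step 1 gives $-\kappa\le\delta(w)\le0$.

Let $m$ witness non-resonance. Choose $\beta$ with $|\beta|=|m|$, and put $g(u)=\langle m,u\rangle-\langle\beta,p\rangle$. Let $a$ and $b$ be the minimum and maximum of $g$ on $A_j$. Then $b-a\le\rho$ and $[a,b]\cap d\mathbb Z=\varnothing$. By Lemma 2.2(a) and (2.2), we have $\Psi(A_j,g)\circ F\cong F_j$. We obtain morphisms
$$T_aF_j\to F_j\to T_bF_j$$
whose composite is $\tau_{b-a}$. The first induces maps $f\colon V_c(F_j)\to V_{c-a}(F_j)$ satisfying
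$$\delta(w')-b\le\delta(fw')\le\delta(w')-a\tag{2.3}$$
for all $w'$. In particular, $f$ reduces lifetimes by at most $\rho$.

The lifetime of $fw$ is at least $r/2-\kappa-\rho>\kappa$. Step 1 and (2.3) give $\operatorname{dist}(a,-\mathcal E)\le2\kappa+\rho$. The same argument for $-g$ gives $\operatorname{dist}(b,\mathcal E)\le2\kappa+\rho$. As $4\kappa+3\rho<r$, the two nearby points coincide, and so lie in $d\mathbb Z$. After changing $\beta$, and replacing $(m,\beta)$ by $(-m,-\beta)$ if necessary, we may therefore assume
$$0<a\le b\le2\kappa+\rho .$$

We claim that $-\kappa\le\delta(f^kw)\le0$ for all $k\ge0$. Suppose this holds for $k$. The element $f^kw$ has level at most $-r/2$, so $f^{k+1}w$ has lifetime at least $r/2-\kappa-\rho>\kappa$. Its death time lies in $[-3\kappa-\rho,0]$ and is within $\kappa$ of a point of $\mathcal E$. That point must be $0$, which proves the claim.

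But (2.3) also gives $\delta(f^kw)\le-ka\to-\infty$. This contradiction completes Step 2.

**Step 3.** *Proof of (i).* Take a nonzero $v\in V_{-r/2}(F)$. By Step 2, $\pi(v)$ vanishes at level $-r/4$. Hence $v$ vanishes at level $-r/4+\kappa<0$, which is impossible.

**Step 4.** *Proof of (ii).* Suppose that $u_1\le\ell$ on $A_0$, where $\rho\le\ell<r$. Choose $c>-r$ with $c+\ell\le0$ and $c+\rho\le-r/2$. Take a nonzero $v\in V_c(F)$. Put $h=\max(u_1,\rho)$ and $W_j=\{u\in A_j,\ \rho\le t<u_1\}$. There is an exact sequence
$$0\to\bigoplus_j\mathbf k_{W_j}\to\mathbf k_{Z\times[\rho,\infty)}\to\mathbf k_{\{u\in Z,\,t\ge h\}}\to0 .$$
By Lemma 2.2(c), $v$ maps to zero in $V_c(\Psi(Z,h)\circ F)$. Therefore $\tau_\rho v=\sum v_j$, where $v_j$ comes from $V_c(\Psi(W_j)\circ F)$.

The map $\mathbf k_{W_0}\to\mathbf k_{Z\times[\ell,\infty)}$ is zero. So $v_0$ vanishes at level $c+\ell\le0$, and hence $v_0=0$. For $j\ge1$, the map $\mathbf k_{W_j}\to\mathbf k_{A_0\times[\rho,\infty)}$ is zero, so $\pi_0v_j=0$. Thus the image of $v$ in $V_{-r/2}(F)$ is nonzero and is killed by $\pi_0$. The argument of Step 3 now gives a contradiction. ∎

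We also need a simple statement about monotone tori.

**Lemma 2.4.** *For $n=2$, no Hamiltonian image of $L(r,r)$ lies in $\mu^{-1}\{|5u_1-u_2|<r/2\}$.*

*Proof.* Otherwise $|5u_1-u_2|\le\varepsilon<r/2$ on $Z$. By Lemma 2.2 and (2.2), the morphism $T_{-\varepsilon}F\to T_\varepsilon F$ factors through $F[8]\cong T_{4r}F$. Here $\mathcal E=\{0\}$. Applying $V_{-r/2}$, we find that an isomorphism of nonzero spaces factors through $V_{7r/2}(F)=0$. ∎

## 3. Proof of Theorem B

By the definition of $d_{\rm BM}$, if no $Y\in\mathcal T$ satisfies
$$X\hookrightarrow Y\hookrightarrow\lambda X,\tag{3.1}$$
then $d_{\rm BM}(X,\mathcal T)\ge\frac12\log\lambda$.

### 3.1. Dimension four

Fix $\rho=1/13$. We first bound the size of the shape of a toric domain by its volume.

**Proposition 3.1.** *Let $Y=\mu^{-1}(\Omega)\in\mathcal T$ and $H\ge1$. Suppose that $(\rho,\rho)\notin\Omega$ and that $\min(u_1,u_2)\le H$ on $\Omega$. Then the set*
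$$\{1/\alpha\mid \alpha\ge4,\ (1,1+\alpha)\in\operatorname{Sh}_H(Y)\}$$
*has measure at most $192\rho^{-4}H^2\operatorname{Vol}(Y)$.*

*Proof.* Let $J=\{\gamma>0\mid\rho(1,1+\gamma)\in\Omega\}$, and define $J'$ in the same way with the coordinates exchanged. These are bounded open sets. Since $\Omega$ is star-shaped and has area $\operatorname{Vol}(Y)$,
$$|J|+|J'|\le2\rho^{-2}\operatorname{Vol}(Y).\tag{3.2}$$
For a component $I$ of $J$, let $\Omega_I$ be the set of $u\in\Omega\cap[\rho,\infty)^2$ with $\gamma(u):=u_2/u_1-1\in I$. Define $\Omega_I$ symmetrically for components of $J'$. The set $\Omega\cap[\rho,\infty)^2$ misses the diagonal, so these relatively open sets partition it.

Call $\alpha\ge4$ *good for $I$* if every compact subset of $\Omega_I$ is non-resonant for $(1,1+\alpha)$. A compact set meets only finitely many $\Omega_I$. By Theorem A(i), an $\alpha$ that is good for every $I$ has $(1,1+\alpha)\notin\operatorname{Sh}_H(Y)$.

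Put $\eta=\rho/(2H)$. In view of (3.2), it suffices to prove
$$\big|\{1/\alpha\mid\alpha\text{ is not good for }I\}\big|\le24\,|I|/\eta^2.\tag{3.3}$$
By symmetry we take $I\subset J$. For $m=(M+k,-k)$, we have $|m|=M$ and $\langle m,u\rangle=u_1(M-k\gamma(u))$. The set (1.1) is $M+\alpha\mathbb Z$.

If $I\subset(0,\eta]$, take $M=0$ and $k=-1$. Then $0<\langle m,u\rangle\le\rho/2$ on $\Omega_I$, so every $\alpha$ is good.

Otherwise choose $\gamma_0\in I$ with $\gamma_0>\eta$. Divide $\mathbb R/\mathbb Z$ into at most $3/\eta$ arcs of length at most $\eta/2$. Among the integers $0\le k\le\eta/(2|I|)$, at least $\eta^2/(6|I|)$ have $k\gamma_0$ in the same arc. Subtracting the smallest of them gives as many integers $k$ in the same range with $|M_k-k\gamma_0|\le\eta/2$ for some $M_k\in\mathbb Z$. The $M_k$ are distinct because $\gamma_0>\eta$. Let $\mathcal M$ be the set of them.

For each such pair, $|M_k-k\gamma|\le\eta$ on $I$. Hence $|\langle m,u\rangle|\le\rho/2$ on $\Omega_I$. If $\alpha$ is not good, it follows that $\operatorname{dist}(M/\alpha,\mathbb Z)\le\rho/8$ for every $M\in\mathcal M$. Thus $x=1/\alpha$ satisfies
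$$\Big|\sum_{M\in\mathcal M}e^{2\pi iMx}\Big|\ge\tfrac12\,\#\mathcal M .$$
By Parseval's identity, the set of such $x\in[0,1]$ has measure at most $4/\#\mathcal M$. This proves (3.3). ∎

*Proof of Theorem B for $n=2$.* Fix $\lambda\ge1$, put $\sigma=\rho/(7\lambda)$, and let $N=\lceil C\lambda^5\rceil$ for a large absolute constant $C$. Use action-angle coordinates $(u_2,\theta)$ on the second factor, with $\theta\in\mathbb R/\mathbb Z$. Let $\Gamma\subset\mathbb C$ be the union of the circles
$$\{u_2=5+i\sigma/N\},\qquad0\le i<N,$$
and the single small cell $\{5\le u_2\le5+2\sigma,\ 0\le\theta\le2/N\}$.

Choose a smooth function $b(\theta)\in[0,1]$ supported in $[0,2/N]$, with integral $1/N$. The curves
$$u_2=5+i\sigma/N+\nu\sigma b(\theta),\qquad0\le\nu\le1,$$
lie in $\Gamma$ and enclose every area in $[5,5+\sigma]$. So $P=\{\pi|z_1|^2=1\}\times\Gamma$ contains a Hamiltonian image of $L(1,1+\alpha)$ for every $\alpha\in[4,4+\sigma]$.

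Let $X$ be the open $N^{-4}$-neighborhood of the union of the segments from the origin to $P$. Thickened cones over a single torus appear in the work of Hermann [He]. The domain $X$ is star-shaped with continuous radial function, and
$$B(\pi N^{-8})\subset X\subset B(7),\qquad \mu(X)\subset\{u_1<2,\ |5u_1-u_2|<3\sigma\}.$$

Outside a ball of radius $O(N^{-2})$, each point of $X$ has the form $(cz_1,cz_2)$ with $0<c\le2$, $\pi|z_1|^2=1$ and $\operatorname{dist}(z_2,\Gamma)=O(N^{-2})$. This neighborhood of $\Gamma$ has area $O(1/N)$. Hence $\operatorname{Vol}(X)=O(1/N)$, with an absolute implied constant.

Suppose that $Y=\mu^{-1}(\Omega)$ satisfies (3.1). Since $3\lambda\sigma<\rho/2$, Lemma 2.4 shows that $(\rho,\rho)\notin\Omega$. The torus $\mu^{-1}(u)$ has displacement energy $\min(u_1,u_2)$ [Ch1], and $\lambda X\subset Z(2\lambda)$. So $\min(u_1,u_2)\le2\lambda$ on $\Omega$. Also $\operatorname{Vol}(Y)\le\lambda^2\operatorname{Vol}(X)$.

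The first embedding in (3.1) and Proposition 3.1 now give
$$\frac14-\frac1{4+\sigma}=O(\lambda^4/N).$$
The left side is at least $\rho/(140\lambda)$, so this is false when $C$ is large. Therefore $d_{\rm BM}(X,\mathcal T)\ge\frac12\log\lambda$.

The capacities of the outer and inner balls have ratio $O(\lambda^{40})$. For large $\Lambda$, take $\lambda=\Lambda^{1/45}$, then rescale and smooth $X$. ∎

### 3.2. Dimensions six and higher

Write $z=x+iy\in\mathbb C^3$, and put
$$U_\varepsilon=\{z\in\mathbb C^3\mid 2\pi|x\times y|<\varepsilon\},\qquad X_\varepsilon=B(3)\cap(U_\varepsilon\times\mathbb C^{n-3}).$$
Then $B(\varepsilon)\subset X_\varepsilon\subset B(3)$ for $\varepsilon<3$. Consider the smooth family of quadrics
$$Q=\{([\zeta_0:\dots:\zeta_3],w)\in\mathbb{CP}^3\times\mathbb C\mid\zeta_1^2+\zeta_2^2+\zeta_3^2=w\zeta_0^2\},\qquad D=Q\cap\{\zeta_0=0\}.$$
Give it the form $\omega=\varepsilon\,\omega_{\rm FS}\oplus\omega_{\rm std}$, normalized so that lines have area $\varepsilon$.

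**Lemma 3.2.** *$Q\setminus D$ is symplectomorphic to $U_\varepsilon$.*

*Proof.* Identify $Q\setminus D$ with $\mathbb C^3$, so that $w=\sum z_i^2$. Then $\omega=\frac i{2\pi}\partial\bar\partial\phi$, where
$$\phi=\varepsilon\log(1+|z|^2)+\pi|w|^2.$$
This function is proper, is invariant under $U(1)\times SO(3)$, and has the origin as its only critical point. So the backward Liouville flow contracts $\mathbb C^3$ to the origin.

In an equivariant Darboux chart, the Liouville form differs from the standard one by the differential of an invariant function of order $O(|z|^3)$. Cutting this function off on a small ball makes the form standard near the origin and preserves the contraction property. Conjugating the Liouville flows then extends the chart to an equivariant symplectic embedding $\iota\colon(\mathbb C^3,\omega)\to(\mathbb C^3,\omega_{\rm std})$.

The embedding preserves the moment maps that vanish at the origin. Thus it pulls back $\pi|z|^2$ and $2\pi|x\times y|$ to
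$$\frac{\varepsilon|z|^2}{1+|z|^2}+2\pi|w|^2\qquad\text{and}\qquad\frac{\varepsilon\sqrt{|z|^4-|w|^2}}{1+|z|^2}.$$
The second function is less than $\varepsilon$. It tends to $\varepsilon$ when $z\to\infty$ with the first function bounded. So $\iota$ is a proper open embedding into the connected set $U_\varepsilon$, and hence is onto. ∎

**Proposition 3.3.** *If $Y=\mu^{-1}(\Omega)\in\mathcal T$ embeds in $U_\varepsilon\times\mathbb C^{n-3}$, then $\min_iu_i\le\varepsilon$ on $\Omega$.*

*Proof.* We use the breaking argument of Cieliebak–Mohnke [CM]. Let $u\in\Omega$ have positive entries, and put $L=\mu^{-1}(u)$. Choose a compact smooth star-shaped toric domain $Y'\subset Y$ with $L$ in its interior. By Lemma 3.2, regard $Y'$ as a subset of $Q'\setminus D'$, where $Q'=Q\times\mathbb C^{n-3}$ and $D'=D\times\mathbb C^{n-3}$. A Lagrangian cannot lie in a complex hypersurface, so there is $q\in L$ with $w(q)\ne0$.

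For the standard complex structure, the holomorphic spheres of area $\varepsilon$ through $q$ are the two lines through $q$ in a smooth quadric surface. Their normal bundles are trivial. They are therefore regular with the point constraint, and they count positively.

Now vary the compatible almost complex structure on a compact subset of $Q'\setminus D'$. Spheres through $q$ stay in a compact set, by the maximum principle for the proper projection $Q'\to\mathbb C^{n-2}$. There is no bubbling, since all spheres have area in $\varepsilon\mathbb Z$. So every such $J$ admits a sphere through $q$ in the class of a line.

Choose $J$ to be $T^n$-invariant on $Y'$, cylindrical near $\partial Y'$, and adapted to an invariant Weinstein neighborhood of $L$ with a flat metric. Stretch the neck around $L$. By [BEHWZ], the spheres converge to a holomorphic building of genus zero.

The building has a nonconstant component in $T^*L$ through $q$. This component has at least two punctures, because no closed geodesic of $L$ is contractible. The sub-building attached to each puncture is topologically a disk bounding a noncontractible geodesic. So each contains a nonconstant component in $Q'\setminus L$.

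The areas of the components in $Q'\setminus L$ add up to $\varepsilon$. Since there are at least two, none is closed, and in particular none lies in $D'$. Their intersection numbers with $D'$ are nonnegative and add up to $1$. Hence one of them, say $\Sigma$, misses $D'$.

The form $\omega$ on $Q'\setminus D'$ has a primitive extending the standard Liouville form of $Y'$. By the integrated maximum principle [AS, Lemma 7.2], a compact holomorphic curve outside $Y'$ with boundary on $\partial Y'$ has nonpositive area in this exact manifold. Therefore $\Sigma\subset Y'$.

The hyperplanes $\{z_i=0\}\cap Y'$ are $J$-holomorphic, being the fixed sets of circles that preserve $J$. So $\Sigma$ has intersection numbers $k_i\ge0$ with them. Its area is $\sum k_iu_i$, which lies in $(0,\varepsilon)$. Hence $\min_i u_i<\varepsilon$. ∎

*Proof of Theorem B for $n\ge3$.* Suppose that $Y=\mu^{-1}(\Omega)$ satisfies (3.1) with $X=X_\varepsilon$. Put $h=\sup_\Omega\min_iu_i$. Proposition 3.3 gives $h\le\lambda\varepsilon$.

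The domain $X_\varepsilon$ contains the closed Lagrangian
$$\{e^{i\theta}x\mid\theta\in\mathbb R,\ x\in\mathbb R^n,\ \pi|x|^2=2\},$$
whose disks have integer areas. Its displacement energy is at least $1$, by Chekanov's theorem that displacement energy bounds the least positive disk area from above [Ch2].

On the other hand, $Y$ lies in $\bigcup_i\{\pi|z_i|^2<h\}$. This union embeds in $Z(a)$ for every $a>nh$, by Cristofaro-Gardiner–Hind [CGH2, Theorem 1.3]. Hence $1\le nh\le n\lambda\varepsilon$, and
$$d_{\rm BM}(X_\varepsilon,\mathcal T)\ge\tfrac12\log\frac1{n\varepsilon}.$$
Take $\varepsilon=3/\Lambda$, rescale by $1/\varepsilon$, and smooth. ∎

## 4. Proof of Theorem C

As in [HZ, Theorem G], we use thin radial spikes. Their directions are chosen arithmetically, so that each spike is non-resonant for the tori along every other one.

Fix an irrational $\alpha_\infty>n$ and distinct primes $a_j>\alpha_\infty$. Put
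$$b_j=\lfloor a_j/\alpha_\infty\rfloor,\qquad \alpha_j=a_j/b_j,\qquad p_j=(1,1+\alpha_j,\dots,1+\alpha_j).$$
The $\alpha_j$ are distinct, exceed $n$, and converge to $\alpha_\infty$. For fixed $j$, we have $a_j\notin\alpha_i\mathbb Z$ for every $i\ne j$, including $i=\infty$. By continuity, $\inf_{i\ne j}\operatorname{dist}(a_j,\alpha_i\mathbb Z)>0$.

We can therefore choose $\varepsilon_j>0$ such that the intervals $[\alpha_j-\varepsilon_j,\alpha_j+\varepsilon_j]$ are pairwise disjoint and
$$b_j\varepsilon_j<\min\Big\{\tfrac12,\ \inf_{i\ne j}\operatorname{dist}(a_j,\alpha_i\mathbb Z)\Big\}.\tag{4.1}$$
Define the convex, relatively open sets
$$C_j(\rho,\ell)=\{u\in\mathbb R^n_{\ge0}\mid u_1<\ell,\ \|u-u_1p_j\|<\varepsilon_j\rho\}.$$

**Lemma 4.1.** *Suppose that $\mu(X)\cap\{u_1\ge\rho\}\subset\bigcup_jC_j(\rho,\ell_j)$. If $(r,(1+\alpha_i)r)\in\operatorname{Sh}_H(X)$, then $r\le\max\{6n\rho,\ell_i\}$.*

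*Proof.* Assume that $r>6n\rho$, and let $L\subset X$ be a corresponding torus. On $C_j(\rho,\ell_j)\cap\{u_1\ge\rho\}$ we have $|u_2/u_1-1-\alpha_j|<\varepsilon_j$, so these sets are disjoint. They cut $\mu(L)\cap\{u_1\ge\rho\}$ into finitely many compact pieces $A_j$.

Let $j\ne i$ and $m=(a_j+b_j,-b_j,0,\dots,0)$. Then $|m|=a_j$, and $|\langle m,u\rangle|\le b_j\varepsilon_j\rho$ on $A_j$. The set (1.1) is $r(a_j+\alpha_i\mathbb Z)$. By (4.1), $A_j$ is non-resonant. Theorem A(ii) shows that $A_i$ has a point with $u_1\ge r$, so $r<\ell_i$. ∎

*Proof of Theorem C.* (i) For $t\in\ell^\infty$, put
$$\rho(t)=\frac{e^{\inf_j t_j}}{6n},\qquad X_t=\mu^{-1}\Big(\bigcup_jC_j(\rho(t),e^{t_j})\Big).$$
These domains are bounded, open, star-shaped and toric. They increase with $t$, and $\lambda X_t=X_{t+\log\lambda}$. This proves the implication from right to left.

For the converse we may assume $\lambda=1$. If $X_t\hookrightarrow X_{t'}$, then $(r,(1+\alpha_i)r)\in\operatorname{Sh}_H(X_{t'})$ for all $r<e^{t_i}$. Lemma 4.1 gives
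$$e^{t_i}\le\max\{6n\rho(t'),e^{t_i'}\}=e^{t_i'}$$
for every $i$, as required. Finally, every separable metric space embeds isometrically in $\ell^\infty$, by the Fréchet embedding.

(ii) Choose $R\ge1$ such that $B(R)$ contains every $\mu^{-1}(C_j(1,2))$. Let $c_0^+$ be the set of nonnegative sequences tending to zero. For $t\in c_0^+$, put
$$Y_t=B(R)\cup\mu^{-1}\Big(\bigcup_jC_j(1,e^{t_j})\Big).$$
Only finitely many spikes leave the ball, so $Y_t$ has continuous radial function.

If $Y_t\hookrightarrow\lambda Y_{t'}$, then Lemma 4.1 with $\rho=\lambda R$ gives
$$e^{t_i}\le\lambda\max\{6nR,e^{t_i'}\}\le6nR\,\lambda\,e^{t_i'}.\tag{4.2}$$
Together with the inclusion $Y_t\subset e^{\|t-t'\|_\infty}Y_{t'}$, this yields
$$\|t-t'\|_\infty-\log(6nR)\le d_{\rm BM}(Y_t,Y_{t'})\le\|t-t'\|_\infty .$$
Smoothing the $Y_t$ changes these distances by a uniformly small amount. By Aharoni's theorem [Ah], every separable metric space is bi-Lipschitz equivalent to a subset of $c_0^+$. This proves (ii). ∎

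*Proof of Corollary 1.2.* Let $t^{(j)}$ have $j$-th entry $\log\Lambda$ and all other entries zero. The domains $R^{-1}Y_{t^{(j)}}$ lie between $B(1)$ and $B(\Lambda)$. By (4.2), embedding one in $\lambda$ times another requires $\lambda\ge\Lambda/(6nR)$. After smoothing, we may take $C_n=7nR$. ∎
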